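# Purity after Blowing Up and Fontaine's Conjecture for Families of $p$-Divisible Groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $O$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with perfect residue field $k$, field of fractions $K$, and index of ramification $e$. Let $X$ be a smooth rigid space over $K$ and let $T$ be a local system of free $\mathbb Z_p$-modules on $X$. Our rigid spaces are quasi-compact and quasi-separated, and we view them as adic spaces. Formal models are flat over $O$.

A Galois lattice over a finite extension $L$ of $K$ is the Tate module of a $p$-divisible group over $O_L$ if and only if it is crystalline with Hodge–Tate weights in $\{0,1\}$. Fontaine conjectured this, and Breuil and Kisin proved it ([Br], [Ki, Cor. 2.2.6]). We say that $T$ has *pointwise good reduction* if its fibre at every classical point of $X$ is such a lattice. We say that $T$ has *good reduction* if it is the Tate module of a $p$-divisible group over some formal model of $X$. The second property implies the first.

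**Question 1.1.** Does pointwise good reduction imply good reduction?

This is Fontaine's conjecture for families. The answer is known to be positive in the following situations:

*(i)* $X$ has dimension $0$ (see [Br], [Ki]);

*(ii)* $X$ has a smooth formal model and $e\le p-2$ (see [LM], combined with [GY]);

*(iii)* $X$ has a regular formal model, and one deletes from it a suitable closed subset of codimension at least $2$ (see [GR], [DLMS], [GY], [Gu], combined with [ALB]).

The difference between (ii) and (iii) is a matter of purity. Faltings and Chai [FaC] asserted that $p$-divisible groups over regular schemes of mixed characteristic extend across codimension $2$. An example of Raynaud, Gabber and Ogus refutes this (see [dJO, Sec. 6]). Vasiu [V] calls a regular scheme $p$-healthy if the assertion holds for it, and studies formally smooth schemes with $e=1$. By [VZ] and [GV], smooth $O$-schemes are $p$-healthy for $e\le p-1$. For $e\ge p$ purity fails already in relative dimension $1$ (see [VZ, Thm. 28] and [Ga]). Guo [Gu, Cor. F] shows that a given group extends exactly when a certain coherent crystal is locally free.

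For polarized abelian schemes the failure is repaired by passing to the closure of the graph in a moduli scheme, as in the proof of [V, Prop. 4.1]. For $p$-divisible groups there is no moduli scheme of finite type, and a priori each truncation could require a further blow-up.

**Problem 1.2.** Let $Y$ be a regular, flat $O$-scheme of finite type. Let $U\supset Y_K$ be an open subscheme with complement of codimension at least $2$. Decide whether every $p$-divisible group over $U$ extends to a single blow-up of $Y$.

We answer both Question 1.1 and Problem 1.2, with no restriction on $p$, $e$, or the singularities of the models of $X$.

**Theorem 1.3.** *If $T$ has pointwise good reduction, then every formal model of $X$ has an admissible blow-up over which $T$ is the Tate module of a $p$-divisible group.*

Together with Tate's theorem [T, Thm. 4], this gives an equivalence of categories

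$$\varinjlim_{\mathfrak X}\ \{p\text{-divisible groups over }\mathfrak X\}\ \xrightarrow{\ \sim\ }\ \left\{\begin{array}{c}\text{local systems on }X\text{ that are crystalline with}\\ \text{weights in }\{0,1\}\text{ at all classical points}\end{array}\right\},$$

where $\mathfrak X$ runs through the formal models of $X$. One half of the proof works for all Hodge–Tate weights. It removes the singularities of the crystals attached to crystalline local systems in [GR], [DLMS] and [Gu].

**Theorem 1.4.** *Assume that $T$ is crystalline at every classical point. Then $X$ has an étale cover by generic fibres of strictly semistable formal schemes, on each of which $T$ is the étale realization of a prismatic $F$-crystal in vector bundles.*

Part (b) of the next statement solves Problem 1.2. It is a form of the assertion of Faltings and Chai that holds in arbitrary ramification.

**Corollary 1.5.** *Let $Y$ be a flat $O$-scheme of finite type with smooth generic fibre, and let $D$ be a $p$-divisible group over $Y_K$. Assume one of the following:*

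*(a) for all finite extensions $L/K$ and all $y\in Y(O_L)$, the group $y^*D$ extends over $O_L$;*

*(b) $Y$ is regular and $D$ extends to an open subscheme whose complement has codimension at least $2$.*

*Then $D$ extends to a blow-up of $Y$ whose centre is supported in the special fibre.*

Section 2 collects what we need about prismatic crystals; the main input there is a theorem of Guo. Section 3 contains two lemmas. The first flattens vector bundles on punctured spectra of Witt rings, and the second detects inertia at classical points. In Section 4 we deduce Theorem 1.4 from the first lemma and Bhatt's theorem on absolute integral closures. We then use the second lemma to descend $p$-divisible groups along étale covers of $X$, however ramified these are on the models.

## 2. The Prismatic Dieudonné Functor

A *chart* is a $p$-adically complete domain $R$ that is $p$-completely étale over

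$$O'[x_1,\dots,x_r,x_{r+1}^{\pm1},\dots,x_d^{\pm1}]/(x_1\cdots x_r-\pi),\qquad 1\le r\le d.$$

Here $O'$ is the ring of integers of a finite extension of $K$, and $\pi$ is a uniformizer of $O'$. A chart is regular and excellent. Put $X_R:=\operatorname{Spa}(R[1/p],R)$. By Hartl's theorem [H, Thm. 1.4], every smooth rigid space is covered by the images of finitely many étale morphisms from spaces $X_R$.

Let $W$ be the Witt ring of the residue field of $O'$. Put $u:=x_1\cdots x_r$, and let $E\in W[u]$ be the Eisenstein polynomial of $\pi$. Let $\mathfrak S$ be the $(p,u)$-complete, completely étale algebra over $W[x_1,\dots,x_r,x_{r+1}^{\pm1},\dots,x_d^{\pm1}]$ with $\mathfrak S/E\mathfrak S=R$. Both $\mathfrak S$ and $\mathfrak S/p\mathfrak S$ are regular domains. The Frobenius lift $\varphi$ of $\mathfrak S$ with $\varphi(x_i)=x_i^p$ is finite and faithfully flat.

The prism $(\mathfrak S,E)$ covers the final object of the absolute prismatic site $R_{\rm pris}$. The terms $\mathfrak S^{(n)}$ of its Čech nerve are flat over $\mathfrak S$ along each projection. Crystals in vector bundles, or in perfect complexes, are the same as descent data over $\mathfrak S^{(\bullet)}$ (see [BS, Prop. 2.7]). An *$F$-crystal* is a crystal $\mathcal M$ with an isomorphism $\varphi^*\mathcal M[1/I]\simeq\mathcal M[1/I]$, where $I$ is the prismatic ideal. Its étale realization depends only on $\mathcal M[1/I]$ and commutes with pull-backs (see [BS, Sec. 3]). For a prism $(A,I)$ we put

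$$U(A):=\operatorname{Spec}(A)\setminus V(p,I).$$

The rings $R_m:=R[x_1^{1/p^m},\dots,x_d^{1/p^m}]$ are regular, and $R_m[1/p]$ is finite étale over $R[1/p]$. The $p$-adic completion $R_\infty$ of their union is perfectoid, integrally closed in $R_\infty[1/p]$, and a quasi-syntomic cover of $R$. The perfection of $\mathfrak S$ is $A_{\inf}(R_\infty)=W(R_\infty^\flat)$. Hence, for a perfectoid $R$-algebra $P$, a choice of compatible $p$-power roots of the $x_i$ in $P$ defines a morphism $\mathfrak S\to A_{\inf}(P)$ in $R_{\rm pris}$.

We use the following four results.

**(A)** (Guo [Gu, Thm. A(v)].) A local system on $X_R$ that is crystalline at all classical points is the étale realization of a coherent, reflexive prismatic $F$-crystal $\mathcal M$. In particular, $M:=\mathcal M(\mathfrak S)$ is a finitely generated, torsion-free $\mathfrak S$-module. As $\mathfrak S$ is regular and the $\mathfrak S^{(n)}$ are flat over it, we may regard $\mathcal M$ as an $F$-crystal in perfect complexes.

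**(B)** (Bhatt [Bh, Thm. 1.1 and Sec. 5].) Let $P$ be the $p$-adic completion of an absolute integral closure of $R$. It is perfectoid and integrally closed in $P[1/p]$. The map $R/pR\to P/pP$ is faithfully flat. Consequently, a map $\mathfrak S\to A_{\inf}(P)$ as above is $(p,E)$-completely faithfully flat. It is then faithfully flat, because $\mathfrak S$ is noetherian and both rings are complete.

**(C)** (Anschütz–Le Bras [ALB, Thm. 4.74].) The prismatic Dieudonné functor $\mathbb D$ is an antiequivalence from $p$-divisible groups over $R$ to $F$-crystals in vector bundles $(\mathcal N,\varphi_{\mathcal N})$ for which $\varphi_{\mathcal N}$ and $E\varphi_{\mathcal N}^{-1}$ are integral over $\mathfrak S$. The admissibility condition of [ALB] is automatic here, since it is quasi-syntomic local and holds over $R_\infty$ (see [ALB, Props. 4.9, 4.12]). The étale realization of $\mathbb D(G)$ is the dual of $T_pG$. Indeed, applying $\mathbb D$ to homomorphisms $\mathbb Q_p/\mathbb Z_p\to G$ over perfectoid rings gives the comparison map, and it is bijective on geometric fibres (see [SW, Thm. 14.4.1] and [DLMS, Prop. 3.35]).

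**(D)** (Bhatt–Scholze [BS, Thm. 5.6].) For $L/K$ finite, étale realization is fully faithful on $F$-crystals in vector bundles over $O_L$.

Statements like the next one occur in [DLMS] and [Gu]. We include a proof, modelled on [BMS, Prop. 4.3].

**Proposition 2.1.** *Let $M$ be a finitely generated, torsion-free $\mathfrak S$-module such that $\varphi^*M[1/E]\simeq M[1/E]$. Then $M$ is locally free over $U(\mathfrak S)$.*

*Proof.* Let $h$ be the rank of $M$ and let $J$ be its $h$-th Fitting ideal. The non-free locus of $M$ is $V(J)$, and $\varphi(J)\mathfrak S[1/E]=J\mathfrak S[1/E]$.

In a noetherian domain of characteristic $p$, a nonzero ideal equal to its Frobenius power is the unit ideal. We have $J\not\subset p\mathfrak S$ because $M$ is torsion-free, and $E$ is a power of $u$ modulo $p$. Hence $u^N\in J+p\mathfrak S$ for some $N$.

Let $i\le r$, let $\mathfrak q$ be a prime minimal over $x_i$, and let $A:=\mathfrak S/\mathfrak q$. The ring $A$ is $p$-completely smooth over $W$, the map $\varphi$ induces a flat endomorphism of it, and $E$ maps to $p$ times a unit. Since $\varphi$ multiplies the $\mathfrak q$-adic valuation by $p$, the valuation of $J$ at $\mathfrak q$ is $0$. Thus $JA\ne0$.

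The $p$-saturation $J'$ of $JA$ satisfies $\varphi(J')A=J'$ by flatness, and it is nonzero modulo $p$. So $J'=A$. Letting $i$ and $\mathfrak q$ vary and enlarging $N$, we get $p^N\in J+u\mathfrak S$. Therefore every homomorphism $z:\mathfrak S\to O_{\overline K}$ that kills $J$ satisfies

$$|p|^N\le |z(u)|\le |p|^{1/N}.\tag{1}$$

Suppose that $J$ contains no power of $p$. Then such a $z$ exists, as $\mathfrak S$ is formally of finite type over $W$. For any $z:\mathfrak S\to O_{\overline K}$ with $|z(u)|\neq|\pi|$ we have $z(E)\ne0$, so $z$ kills $J$ if and only if $z\varphi$ does. Replacing $z$ by $z\varphi$ raises $|z(u)|$ to the $p$-th power. By the first inequality of (1), iteration leads to a homomorphism $z_0$ that kills $J$ and has $|z_0(u)|=|\pi|$.

As $\varphi$ is finite and faithfully flat, there are $z_1,z_2,\dots$ with $z_n\varphi=z_{n-1}$. We have $|z_n(u)|=|\pi|^{1/p^n}$, so every $z_n$ kills $J$. This contradicts the second inequality of (1). Hence $J$ contains a power of $p$, and $V(J)\subset V(p,u)=V(p,E)$. $\square$

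**Proposition 2.2.** *Let $T$ be a local system on $X_R$ with pointwise good reduction. Assume that $T^\vee$ is the étale realization of an $F$-crystal in vector bundles $\mathcal N$. Then $T$ is the Tate module of a $p$-divisible group over $R$.*

*Proof.* Put $N:=\mathcal N(\mathfrak S)$. By (C) it suffices to show that $\varphi_N$ and $E\varphi_N^{-1}$ are integral. Embed $\operatorname{Hom}(\varphi^*N,N)$ and $\operatorname{Hom}(N,\varphi^*N)$ as direct summands of free modules. Suppose that some coordinate of $\varphi_N$ or $E\varphi_N^{-1}$ equals $a/E^n$, with $n\geq1$ and $a\in\mathfrak S\setminus E\mathfrak S$.

Choose a point $x:R\to O_L$, with $L/K$ finite, that does not kill the image of $a$ in $R$. We have $T_x=T_pH$ for a $p$-divisible group $H$ over $O_L$, and $x^*\mathcal N\simeq\mathbb D(H)$ by (D). Let $\mathbf C$ be the completion of $\overline K$ and lift $x$ to a morphism of prisms $\iota:\mathfrak S\to A_{\inf}(O_{\mathbf C})$. As $\mathbb D(H)$ is a Dieudonné crystal, $\iota(a/E^n)$ lies in $A_{\inf}(O_{\mathbf C})$. So $\iota(a)$ is divisible by $\iota(E)$, which means that $x$ kills $a$. This is a contradiction. $\square$

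## 3. Two Lemmas

Let $(S[1/t],S)$ be a perfectoid Huber pair of characteristic $p$, with pseudo-uniformizer $t\in S$. For a rational subset $V$ of $\operatorname{Spa}(S[1/t],S)$, put

$$S_V:=\mathcal O^+(V),\qquad U_V:=\operatorname{Spec}(W(S_V))\setminus V(p,[t]).$$

The sequence $(p,[t])$ is regular, so $\Gamma(U_V,\mathcal O)=W(S_V)$.

**Lemma 3.1.** *Let $\mathcal E$ be a vector bundle of rank $h$ on $\operatorname{Spec}(W(S))\setminus V(p,[t])$. Then $\operatorname{Spa}(S[1/t],S)$ has a finite cover by rational subsets $V$ such that the pull-back of $\mathcal E$ to $U_V$ is free.*

*Proof.* Let $M_V:=\Gamma(U_V,\mathcal E)$. Let $L_V$ be the finite projective $S_V[1/t]$-module of sections of $\mathcal E/p\mathcal E$ over $U_V$. Then $M_V$ has no $p$-torsion, and $M_V/pM_V$ embeds in $L_V$.

We say that a finite family $(m_i)$ in $M_V$ has *level* $s\ge0$ if it generates the bundle over $U_V$ and

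$$p^sM_{V'}\subset\sum_iW(S_{V'})\,m_i\quad\text{for all rational subsets }V'\subset V.$$

Such a family exists over the whole space. Indeed, by quasi-affineness $\mathcal E$ and $\mathcal E^\vee$ are generated by finitely many global sections $m_i$ and $n_j$. The locus $p\neq 0$ is affine, so

$$p^s\,\mathrm{id}_{\mathcal E}=\sum_{i,j} a_{ij}\,n_j\otimes m_i$$

for some $s$ and some $a_{ij}\in W(S)$. This identity survives pull-back, and $n_j(m)\in W(S_{V'})$ for $m\in M_{V'}$. So $(m_i)$ has level $s$.

We now argue by induction on $s$. Let $(m_i)$ have level $s$ over $V$. We are free to replace $V$ by the members of a finite rational cover, so we can assume that $L_V$ is free. The $h\times h$ minors of the images $\bar m_i\in L_V$ generate the unit ideal of $S_V[1/t]$. We can therefore also assume that one minor, formed from members $e_1,\dots,e_h$ of the family, has the largest absolute value at every point of $V$.

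Then $\bar e_1,\dots,\bar e_h$ is a basis of $L_V$. By Cramer's rule, $\bar m_i=\sum_ac_{ia}\bar e_a$ with $c_{ia}\in S_V$. Thus

$$m_i=\sum_a[c_{ia}]\,e_a+p\,m_i',\qquad m_i'\in M_V.\tag{2}$$

If $s=0$, then $M_V$ is finitely generated by the $m_i$. By (2) and Nakayama's lemma it is generated by $e_1,\dots,e_h$. These $h$ sections generate a bundle of rank $h$, so they form a basis of it.

Let $s\ge1$. For $V'\subset V$ and $m\in M_{V'}$, equation (2) gives

$$p^sm=\sum_a\alpha_ae_a+p\sum_i\beta_im_i',\qquad \alpha_a,\beta_i\in W(S_{V'}).$$

The $\bar e_a$ form a basis of $L_{V'}$, and $S_{V'}\subset S_{V'}[1/t]$. So reduction modulo $p$ shows that each $\alpha_a$ is divisible by $p$. After dividing by $p$, we see that the family formed by the $e_a$ and the $m_i'$ has level $s-1$. $\square$

**Remark 3.2.** For valuation rings, Lemma 3.1 is a theorem of Kedlaya [Ke]. Extension results that are local for the $v$-topology can be found in [GIZ]. We need rational subsets because they descend to noetherian levels. The step (2) is an elementary modification in the spirit of [La].

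We call an automorphism *inertial* at a point, or at a valuation ring, if it preserves it and acts trivially on its residue field. Let $I_K$ be the inertia subgroup of $\operatorname{Gal}(\overline K/K)$.

**Lemma 3.3.** *Let $B$ be a finitely generated $O$-algebra, and let $\gamma$ be an $O$-automorphism of $B$ whose order is a power of a prime $\ell$. Let $\mathfrak p$ be a $\gamma$-stable prime ideal with $p\notin\mathfrak p$. Let $\mathcal V$ be a valuation ring of $\operatorname{Frac}(B/\mathfrak p)$ that contains $B/\mathfrak p$ and has residue characteristic $p$, and let $y\in\operatorname{Spec}(B)$ be its centre.*

*If $\gamma$ is inertial at $\mathcal V$, then there are an $O$-homomorphism $\xi:B\to O_{\overline K}$ and an element $\sigma\in I_K$ such that $\xi\gamma=\sigma\xi$ and $\xi$ specializes to a point of the closure of $y$.*

*Proof.* *Step 1. Reduction to a regular ring.* We can assume that $\mathfrak p=0$. By de Jong's equivariant alteration theorem [dJ, Thm. 5.13, Cor. 5.15], there is a regular integral scheme $Z$, proper and generically finite over $\operatorname{Spec}(B)$, with the following property. Its function field is Galois over $\operatorname{Frac}(B)^\gamma$, and the Galois group acts on $Z$.

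Extend $\mathcal V$ to a valuation ring $\mathcal V'$ of this function field. The inertia group of $\mathcal V'$ surjects onto that of $\mathcal V$, which is $\langle\gamma\rangle$. So $\gamma$ lifts to an element $\delta$ of $\ell$-power order that is inertial at $\mathcal V'$. Then $\delta$ is inertial at the centre of $\mathcal V'$ on $Z$, and hence at a closed point in the closure of this centre.

Extend scalars to the strict henselization $O^{\rm sh}\subset O_{\overline K}$. We obtain a regular domain $C$, flat and of finite type over $O^{\rm sh}$, with an action of $\delta$. We also obtain a fixed closed point $w$ of its special fibre, lying over the closure of $y$. It suffices to find $\xi:C\to O_{\overline K}$ specializing to $w$ and $\sigma\in I_K$ with $\xi\delta=\sigma\xi$. If $\delta$ acts trivially on $C$, any $\xi$ specializing to $w$ will do. So we assume that $\delta$ has order $\ell^a>1$ on $C$.

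*Step 2. A divisor at which $\delta$ is inertial.* Let $\mathfrak m$ be the maximal ideal of $C_w$. Let $\zeta\in\bar k$ be a primitive $\ell^a$-th root of unity if $\ell\ne p$, and let $\zeta=1$ if $\ell=p$. Choose regular parameters $t_1,\dots,t_n$ that triangularize the action on $\mathfrak m/\mathfrak m^2$:

$$\delta(t_i)\equiv\zeta^{b_i}t_i+\sum_{j<i}c_{ij}t_j\pmod{\mathfrak m^2}.$$

The $b_i$ matter only modulo the order of $\zeta$. So we can choose them positive, with $b_1>\dots>b_n$ and $b_1<2b_n$.

Let $v$ be the monomial valuation of $C_w$ with $v(t_i)=b_i$. Its graded ring is $\bar k[t_1,\dots,t_n]$. By the choice of weights, $\delta$ preserves $v$ and acts on the graded piece of degree $j$ as the scalar $\zeta^j$. The residue field of $v$ consists of quotients of homogeneous elements of equal degree. Hence $\delta$ is inertial at $v$.

This residue field has transcendence degree $n-1$ over $\bar k$. Adjoin to $C$ lifts of a transcendence basis together with their conjugates, and normalize. We get a normal, $\delta$-stable, finitely generated $C$-algebra $C'\subset\operatorname{Frac}(C)$. By the dimension inequality, the centre $\mathfrak q$ of $v$ on $C'$ has height $1$. The prime $\mathfrak q$ lies over $w$, and $\delta$ is inertial at it.

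*Step 3. A curve.* Put $C_0:=(C')^{\delta}$, $C_1:=(C')^{\delta^\ell}$ and $\mathfrak q_0:=\mathfrak q\cap C_0$. At $\mathfrak q_0$, the map $C_0\to C_1$ is an extension of discrete valuation rings of degree $\ell$ with purely inseparable residue extension. So either its index of ramification is $\ell$, or $\ell=p$ and its residue extension has degree $p$.

In the first case let $z$ be a uniformizer of the larger ring. In the second case let $z$ lift a generator of the residue extension. Let $f(\tau)$ be the minimal polynomial of $z$; it has degree $\ell$. After inverting an element of $C_0\setminus\mathfrak q_0$, we can assume that $z\in C_1$, that $\mathfrak q_0=sC_0$, that $C_0/sC_0$ is smooth over $\bar k$, and that one of the following holds:

- $f\equiv \tau^\ell\pmod s$, and $f(0)/s$ is a unit;
- $f\equiv \tau^p-b\pmod s$, and $db$ vanishes nowhere on $\operatorname{Spec}(C_0/sC_0)$.

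Choose a maximal ideal $\mathfrak n\supset\mathfrak q_0$. In the second case replace $z$ by $z-c$, where $c\in O^{\rm sh}$ satisfies $c^p\equiv b\pmod{\mathfrak n}$. In both cases we now have $f\equiv \tau^\ell\pmod{\mathfrak n}$ and $f(0)\notin\mathfrak n^2$.

Complete $f(0)$ to a regular system of parameters $f(0),y_2,\dots,y_n$ of $(C_0)_{\mathfrak n}$. The elements $y_n-f(0)^j$, for $j\ge1$, generate distinct primes of height $1$. So one of these primes does not contain $p$. Dividing by it and repeating, we reach a quotient $\Lambda$ of $(C_0)_{\mathfrak n}$ that is a discrete valuation ring of characteristic $0$ with uniformizer $f(0)$.

As $O^{\rm sh}$ is henselian, $\Lambda$ is finite over it. We embed $L:=\operatorname{Frac}(\Lambda)$ in $\overline K$ over $O^{\rm sh}$, so that $\operatorname{Gal}(\overline K/L)\subset I_K$. The polynomial $f$ is Eisenstein over $\Lambda$, so it has no root in $L$.

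Extend $C_0\to\Lambda$ to $\xi:C'\to O_{\overline K}$. Then $\xi$ specializes to a point of $V(\mathfrak q)$, which lies over $w$. For each $\sigma\in\operatorname{Gal}(\overline K/L)$ we have $\sigma\xi=\xi\delta^i$ for some $i$, and the elements $\delta^i$ arising in this way form a subgroup of $\langle\delta\rangle$. If this subgroup were contained in $\langle\delta^\ell\rangle$, then $\xi(z)$ would be a root of $f$ in $L$. So the subgroup contains $\delta$. $\square$

**Remark 3.4.** Step 3 follows the key lemma of Kerz and Schmidt [KS, Lemma 2.4]. The idea of testing an inertia action at a ramified classical point is used in [GY] for covers between smooth models.

## 4. Proof of Theorem 1.3

We first prove Theorem 1.4. By Hartl's theorem it follows from the next proposition.

**Proposition 4.1.** *Let $R$ be a chart and let $T$ be a local system on $X_R$ that is crystalline at all classical points. Then $X_R$ is covered by finitely many étale morphisms $X_{R'}\to X_R$, where each $R'$ is a chart over which $T$ is the étale realization of an $F$-crystal in vector bundles.*

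*Proof.* Let $\mathcal M$ and $M$ be as in (A). By Proposition 2.1, $M$ is a vector bundle over $U(\mathfrak S)$, say of rank $h$. We apply Lemma 3.1 to its pull-back, with $S=R_\infty^\flat$ and $t=(x_1\cdots x_r)^\flat$. By tilting [S, Thm. 6.3], the space $\operatorname{Spa}(R_\infty[1/p],R_\infty)$ has a finite cover by rational subsets $V$ such that $M$ becomes free over $U(A_{\inf}(\mathcal O^+(V)))$.

For $m$ large, the sets $V$ are the inverse images of rational subsets $V_m$ that cover $\operatorname{Spa}(R_m[1/p],R_m)$. The latter space is a finite étale cover of $X_R$. Cover each $V_m$ by finitely many étale morphisms $X_{R'}\to V_m$, with $R'$ a chart. We show that each such $R'$ has the required property. Let $(\mathfrak S',E')$ be its prism.

Let $P$ be the completed absolute integral closure of $R'$ and put $A:=A_{\inf}(P)$. By (B) there is a faithfully flat morphism of prisms $\mathfrak S'\to A$. Extend $R_m\to R'\to P$ to a homomorphism $R_\infty\to P$. It factors through $\mathcal O^+(V)$, since $X_{R'}$ maps to $V_m$. So we get a morphism $\mathfrak S\to A$ along which $M$ becomes free over $U(A)$.

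Both $\mathfrak S\to A$ and $\mathfrak S'\to A$ are morphisms in $R_{\rm pris}$. Hence the perfect complex $\mathcal M(\mathfrak S')$ satisfies

$$\mathcal M(\mathfrak S')\otimes^L_{\mathfrak S'}A\simeq M\otimes^L_{\mathfrak S}A.$$

By faithful flatness, $\mathcal M(\mathfrak S')$ restricts to a vector bundle over $U(\mathfrak S')$. Let $N$ be its module of sections over $U(\mathfrak S')$. Flat base change gives

$$N\otimes_{\mathfrak S'}A\simeq\Gamma(U(A),\mathcal O^h)=A^h.$$

Thus $N$ is a finite projective $\mathfrak S'$-module.

Again by flat base change, the extension of $N$ to $\mathfrak S'^{(n)}$ along any projection is the module of sections of $\mathcal M(\mathfrak S'^{(n)})$ over $U(\mathfrak S'^{(n)})$. So $N$ inherits a descent datum. It also inherits a compatible Frobenius, because $N[1/E']=\mathcal M(\mathfrak S')[1/E']$. The resulting $F$-crystal in vector bundles agrees with the pull-back of $\mathcal M$ after inverting $I$. Hence its étale realization is $T$. $\square$

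Formal models are excellent, so we can always normalize them. Over a normal model the Tate module functor is fully faithful [T, Thm. 4]. Together with Raynaud's theory of models [BL, Sec. 4], this gives two facts.

**(E)** Good reduction is preserved by pull-back along morphisms of smooth rigid spaces.

**(F)** If $X$ is a finite union of quasi-compact open subspaces $X_i$ and $T$ has good reduction on each $X_i$, then $T$ has good reduction.

For (F), choose a normal model of $X$ in which each $X_i$ is the generic fibre of an open subset that dominates the given model of $X_i$. The $p$-divisible groups then glue by full faithfulness.

**Proposition 4.2.** *Let $X'\to X$ be a finite étale torsor of smooth affinoids under a finite group $\Gamma$. If $T$ has pointwise good reduction on $X$ and good reduction on $X'$, then $T$ has good reduction on $X$.*

*Proof.* By a *$\Gamma$-model* we mean the normalized blow-up of $\operatorname{Spf}(\mathcal O^+(X'))$ along a $\Gamma$-stable open ideal. These models are cofinal among all models of $X'$, and each is covered by $\Gamma$-stable affine open subsets. We consider only $\Gamma$-models that dominate a fixed one, $\mathfrak X'_0$, over which $T$ is the Tate module of a $p$-divisible group $G$. By Tate's theorem, $G$ is $\Gamma$-equivariant.

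*Step 1. There is a $\Gamma$-model on which the inertia group of every point acts trivially on the fibre of $G$.*

It suffices to treat one element $\gamma\in\Gamma$ of prime power order. For a $\Gamma$-model $\mathfrak X'$, let $Z(\mathfrak X')$ be the set of points of the special fibre at which $\gamma$ is inertial and acts nontrivially on the fibre of $G$.

The inertial points form the closed fixed locus of $\gamma$, and over this locus $\gamma$ defines an automorphism of $G$. By rigidity of homomorphisms of $p$-divisible groups, the points where this automorphism is the identity form a union of connected components. Hence $Z(\mathfrak X')$ is closed. Morphisms of $\Gamma$-models respect these sets.

Suppose that no $Z(\mathfrak X')$ is empty. Then their inverse limit is nonempty. The inverse limit of the models is the space $X'$ (see [S, Thm. 2.22]), and the residue field of $\mathcal O^+_{X',x}$ is the union of the residue fields of the specializations of $x$. So there is a point $x\in X'$ at whose valuation ring $\gamma$ is inertial and which specializes to a point $y\in Z(\mathfrak X_0')$.

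Let $\operatorname{Spf}(B)$ be a $\Gamma$-stable affine neighbourhood of $y$ in $\mathfrak X_0'$, and let $A:=B^\Gamma$. Then $A[1/p]$ is smooth and $B[1/p]$ is a $\Gamma$-torsor over it. By [E, Thm. 7], $A$ is the completion of a finitely generated $O$-algebra $A_0$. After replacing $A_0$ by an étale algebra with the same completion, the torsor comes from $A_0[1/p]$ (see [E, Thm. 5]). The integral closure $B_0$ of $A_0$ in this torsor is a finitely generated $O$-algebra with a $\Gamma$-action, and its completion is $B$.

Apply Lemma 3.3 to $B_0$ and to the valuation induced by $x$. We obtain $\xi:B\to O_{\overline K}$ and $\sigma\in I_K$ with $\xi\gamma=\sigma\xi$. Moreover, $\xi$ specializes to a point of the closed set $Z(\mathfrak X'_0)$.

The image $\xi(A)$ generates a finite extension $L$ of $K$ that is fixed by $\sigma$, and $\xi|_A$ is a classical point of $X$. By hypothesis, the fibre of $T$ at this point is $T_pH$ for a $p$-divisible group $H$ over $O_L$. Let $L'/L$ be a finite Galois extension containing $\xi(B)$. Tate's theorem gives $\xi^*G\simeq H_{O_{L'}}$.

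Under this isomorphism the action of $\gamma$ corresponds to the natural action of $\sigma$, since this is so on generic fibres. But $\sigma$ acts trivially on the special fibre of $H_{O_{L'}}$. So $\xi$ does not specialize to a point of $Z(\mathfrak X_0')$. This contradiction completes Step 1.

*Step 2. If $\mathfrak X'$ is as in Step 1, then $G$ descends to the model $\mathfrak X'/\Gamma$ of $X$.*

Let $\operatorname{Spf}(B)\subset\mathfrak X'$ be a $\Gamma$-stable affine open subset and let $A:=B^\Gamma$. Let $\Lambda$ be the completed strict henselization of $A$ at a maximal ideal. Then $B\otimes_A\Lambda$ is a product of complete local rings with residue field $\bar k$, permuted transitively by $\Gamma$. Let $\Lambda_1$ be one factor and let $\Gamma_1$ be its stabilizer. The group $\Gamma_1$ is the inertia group of a point of $\mathfrak X'$, and $\Lambda=\Lambda_1^{\Gamma_1}$ because $\Lambda$ is flat over $A$.

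Let $G_0$ be the special fibre of $G_{\Lambda_1}$ and let $\mathcal D$ be its universal deformation ring over $W(\bar k)$ (see [I]). The deformation $G_{\Lambda_1}$ is classified by a homomorphism $\rho:\mathcal D\to\Lambda_1$. For $\gamma\in\Gamma_1$, the isomorphism $\gamma^*G_{\Lambda_1}\simeq G_{\Lambda_1}$ lifts the identity of $G_0$, by Step 1. Hence $\gamma\rho=\rho$, and $\rho$ takes values in $\Lambda$.

So $G_{\Lambda_1}\simeq H_{\Lambda_1}$ for a $p$-divisible group $H$ over $\Lambda$. This isomorphism is $\Gamma_1$-equivariant, because a deformation has no nontrivial automorphisms.

Put $\mathcal A_n:=\mathcal O(G[p^n])^\Gamma$, a finite $A$-algebra. Invariants commute with flat base change, so $\mathcal A_n\otimes_A\Lambda\simeq\mathcal O(H[p^n])$. This holds at every maximal ideal of $A$. Therefore $\mathcal A_n$ is projective over $A$, and $\mathcal A_n\otimes_AB=\mathcal O(G[p^n])$.

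It follows that the comultiplications and the transition maps descend to the $\mathcal A_n$. They define a $p$-divisible group over $A$, as one checks over each $\Lambda$. Its Tate module is $T$, by Galois descent on the generic fibre. The construction is canonical, so it glues over $\mathfrak X'/\Gamma$. $\square$

**Conclusion 4.3.** Let $T$ have pointwise good reduction on $X$. Apply Theorem 1.4 to $T^\vee$ and then use Proposition 2.2. We obtain an étale surjection $X''\to X$ such that $T$ has good reduction on $X''$.

Let $x\in X$ and choose $x''\in X''$ above it. By [Hu, Lemma 2.2.8], an affinoid neighbourhood $V''$ of $x''$ is open in a finite étale cover of an affinoid neighbourhood $V$ of $x$. Let $V'\to V$ be a torsor under a finite group $\Gamma$ that surjects onto this cover.

The $\Gamma$-translates of the inverse image of $V''$ in $V'$ cover the fibre over $x$. Finite morphisms are closed, so after shrinking $V$ around $x$ these translates cover $V'$. By (E) and (F), $T$ has good reduction on $V'$. By Proposition 4.2 it has good reduction on $V$.

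Finitely many such $V$ cover $X$, so $T$ has good reduction on $X$ by (F). Any given model of $X$ has an admissible blow-up that dominates the model just obtained. This proves Theorem 1.3.

It remains to prove Corollary 1.5. Let $X$ be the generic fibre of the $p$-adic completion $\widehat Y$, and let $T$ be the Tate module of $D$ on $X$. In case (a), $T$ has pointwise good reduction by definition.

In case (b), $T$ is crystalline at the Shilov points of $X$. By [Gu, Thm. D], a local system on the generic fibre of a regular formal scheme that is crystalline at the Shilov points is crystalline at all classical points (see also the discussion before [Gu, Cor. F]). The Hodge–Tate weights are constant on the connected components of $X$ (see [LZ]). Each component contains a classical point that specializes into the open subscheme to which $D$ extends. So the weights lie in $\{0,1\}$, and again $T$ has pointwise good reduction.

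By Theorem 1.3, $T$ comes from a $p$-divisible group $G$ over the blow-up of $\widehat Y$ along a coherent ideal containing a power of $p$. This ideal comes from $Y$, so the formal blow-up is the completion of a blow-up $Y'$ of $Y$. On each affine open subscheme of $Y'$, formal gluing along $p$ joins $G[p^n]$ and $D[p^n]$ to a finite flat group scheme. These group schemes form a $p$-divisible group over $Y'$ that extends $D$. $\square$

**Remark 4.4.** In case (b), Tate's theorem shows that over the normalization of $Y'$ the extension agrees with the given one wherever the latter is defined. We do not claim that the centre of the blow-up can be chosen disjoint from that locus.
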